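\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\def\K{\mathbb K}\def\A{\mathbb A}\def\Z{\mathbb Z}
\def\m{\mathbf m}\def\dd{\mathbf d}
\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\Si{\Sigma}\def\Om{\Omega}\def\Ga{\Gamma}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\th{\theta}
\begin{document}
\title{Indecomposables in hereditary categories.\\
Projective parameter spaces and Kac's cell conjecture}
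\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joyce's Ringel--Hall Lie algebra consists of constructible functions on the set of isomorphism classes of indecomposable objects in an abelian category. We determine this set, up to constructible bijection, in every indivisible class, for quivers without loops and for curves.

For a quiver it is a disjoint union of affine spaces, counted by the Kac polynomial. This proves the constructible form of Kac's cell conjecture for all indivisible roots, in all characteristics. For a curve of genus at least two in characteristic zero, the indecomposable bundles of coprime rank and degree and fixed determinant are parametrized by a smooth projective variety, the moduli space of stable systems of Hodge bundles.

The proof is a wall-crossing argument for indecomposables. Its main step shows that twisted quiver moduli spaces are unchanged, up to cutting and pasting, when all Brauer classes are inverted.
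\end{abstract}

\section{Introduction}

Let $\K$ be an algebraically closed field. For suitable abelian categories over $\K$, Joyce \cite[\S4.4]{J2} showed that the constructible functions supported on indecomposables form a Lie subalgebra of the Ringel--Hall algebra. Its part in class $\al$ is the space of constructible functions on the set $\Ind(\al)$ of isomorphism classes of indecomposables. When the category is wild, $\Ind(\al)$ has no natural structure of variety. The appropriate notion of isomorphism for it is Joyce's \emph{pseudoisomorphism} \cite{J1}, a bijection with constructible graph. Between varieties in characteristic zero, this is the same as a piecewise isomorphism.

For a quiver $Q$, Kac \cite{Kac} proved that the absolutely indecomposable representations of dimension $\al$ over $\mathbb F_q$ are counted by a polynomial $A_\al(q)=\sum_ic_iq^i$. His Conjecture 3 says that $\Ind(Q,\al)$ is a union of affine cells, with $c_i$ cells of dimension $i$. As Kinser and Weist \cite{KW} observe, the conjecture needs an interpretation, because $\Ind(Q,\al)$ is not a variety. We read it in terms of pseudoisomorphisms.

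\begin{thm}\label{A}
Let $Q$ be a finite quiver without loops, and $\al$ an indivisible dimension vector. In any characteristic there is a pseudoisomorphism
\[\Ind(Q,\al)\cong\coprod\nolimits_i(\A^i)^{\amalg c_i}.\]
If $Q$ is acyclic, $\Ind(Q,\al)$ is also pseudoisomorphic to the smooth projective variety of $\th$-stable graded preprojective modules of dimension $\al$ up to shift, for any generic $\th$.
\end{thm}

\begin{thm}\label{B}
Let $\K$ have characteristic zero. Let $C$ be a smooth projective curve of genus $g\ge2$, and $L$ a line bundle of degree coprime to $r$. The set of all indecomposable bundles of rank $r$ and determinant $L$ is pseudoisomorphic to the smooth projective variety of stable systems of Hodge bundles of rank $r$ and determinant $L$, up to shift.
\end{thm}

Here is the closest earlier work. Crawley-Boevey and Van den Bergh \cite{CBV} proved $c_i\ge0$ for indivisible $\al$ by counting points of quiver varieties, and \cite{HLRV} removed the restriction on $\al$. Schiffmann \cite{Sch} related the numbers of indecomposable bundles and stable Higgs bundles. Dobrovolska, Ginzburg and Travkin \cite{DGT} treated both cases by Fourier transform. These results concern point counts and cohomology, and do not parametrize the indecomposables. Kinser and Weist \cite{KW} construct cells for particular roots.

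Even an identity in the Grothendieck ring of varieties would not give our theorems, since it need not come from a piecewise isomorphism \cite{Bor}. So we may not invert the class of $\A^1$, as stack algebras do, and we must bound the dimension of everything we cancel. The role of such bounds is explained by Lin and Shinder \cite{LS}.

After background in \S\ref{s2}, the proof has three parts. In \S\ref{s4} we pass from indecomposables to stable objects through a sequence of walls. At each wall a space of extensions is replaced by its dual. The moves resemble Simpson's modifications of connections \cite{Sim2}, and the variation of stability for chains in \cite{GHS}. To compare a space with its dual we use a reduction of matrix problems in the style of Belitskii \cite{Ser}, ending with a quiver and its reverse.

Transposition matches the representations of these two quivers. But in families the quiver is twisted by Brauer classes, and transposition inverts them. The simplest example asks us to compare generalized Severi--Brauer varieties of an algebra and its opposite. This is the main difficulty, and we resolve it in \S\ref{s3}, using parabolic bundles on $\mathbb P^1$. Finally \S\ref{s5} cuts the stable objects into cells. Both sections use local quivers \cite{AL} and torus localization \cite{Wei}.

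Our bijections depend on choices, and we do not claim that the cells are locally closed. We prove nothing for divisible $\al$.

\section{Background material}\label{s2}

\subsection{Constructible sets}

Fix an algebraically closed field $\Om\supset\K$ of sufficiently large transcendence degree. By a \emph{field} $k$ we mean the perfect closure in $\Om$ of a finitely generated extension of $\K$. Constructible sets over $k$ are identified with their $\Om$-points, and $\cong$ means pseudoisomorphism over $k$. A point $x$ generates a field $k(x)$. `Invariant' and `orbit' refer to $\Aut(\Om/k)$ unless another group is named.

We use these standard facts from the model theory of algebraically closed fields \cite{Mar}.
\begin{itemize}
\item Quotients by constructible equivalence relations exist. So the isomorphism classes in a bounded family of objects form a constructible set. A class $x$ has a representative over a finite extension of $k(x)$.
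\item An invariant constructible map is defined over $k$.
\item (\emph{Fibre principle.}) Given $X\to B\leftarrow Y$, if $X_b\cong Y_b$ over $k(b)$ for every $b\in B$, then $X\cong Y$ over $B$.
\end{itemize}
The last follows by spreading out and noetherian induction. It applies equally when finitely many further data, such as algebras and isomorphisms between them, are carried along.

\begin{dfn}
Write $X\approx Y$ if $X\amalg Z\cong Y\amalg Z$ for some $Z$ which is empty or has $\dim Z<\dim X$.
\end{dfn}

This is an equivalence relation. It is compatible with disjoint unions and satisfies the fibre principle. Directly from the definition,
\begin{equation}\label{sub}
X\amalg T\approx Y\amalg T',\quad T\approx T',\quad\dim T<\dim X\quad\Longrightarrow\quad X\approx Y.
\end{equation}

\begin{lem}\label{cancel}
Work over $\K$. Suppose $\dim X=n$, and $X$ contains a set pseudoisomorphic to a dense open subset of $\A^n$. If $X\amalg Z\cong Y\amalg Z$, where $\dim Z<n$ or $Z=\A^n$, then $X\cong Y$.
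\end{lem}

\begin{proof}
Call the bijection $\phi$, and first let $\dim Z<n$. Then $X^0=X\cap\phi^{-1}(Y)$ still contains a dense open subset of $\A^n$. Every irreducible variety of dimension less than $n$ is birational to a subvariety of $\A^n$. So by general translations and noetherian induction we can embed $Z$ in $X^0$, say $X^0\cong V\amalg Z$. Put $X'=X\setminus X^0$ and $Y'=Y\setminus\phi(X^0)$. Then $\phi$ gives $X'\amalg Z\cong Y'\amalg Z$, and
\[X\cong V\amalg Z\amalg X'\cong V\amalg Z\amalg Y'\cong Y.\]

Now let $Z=\A^n$, and let $U\subseteq X$ be a small copy of a dense open subset of $\A^n$. We may assume $\phi(U)\subseteq Z$. For otherwise we shrink $U$ so that $\phi(U)\subseteq Y$, and follow $\phi$ by an involution exchanging $\phi(U)$ with an open subset of $Z$. Shrinking $U$ again, injectivity gives $\phi^2(U)\subseteq Y$. Use $\phi^2$ on $U$ and $\phi$ elsewhere. This gives $X\amalg Z'\cong Y\amalg Z'$ for $Z'=Z\setminus\phi(U)$, and the first case applies.
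\end{proof}

\subsection{Quivers over a field}

\begin{dfn}
A \emph{$k$-quiver} $\Si$ is a finite quiver with a continuous Galois action, together with equivariant classes $\be_v\in\Br k(v)$ at its vertices, such that $\be_v=\be_{v'}$ in $\Br k(e)$ for each arrow $e:v\to v'$. We write $\Si^-$ for the result of negating the $\be_v$, and $\Si^{\rm rev}$ for the result of reversing the arrows.
\end{dfn}

Choose a semisimple $k$-algebra $D$ with one simple factor for each orbit of vertices, having centre $k(v)$ and class $\be_v$. A $D$-bimodule $H$ is determined by the multiplicities $n_{vv'}$ of the simple bimodules in $H\otimes\Om$. These can be any invariant numbers with $\ind(\be_v-\be_{v'})\mid n_{vv'}$, the index being taken over $k(v,v')$. Taking $n_{vv'}$ to be the number of arrows, we define representations of $\Si$ to be modules over the tensor algebra $T_D(H)$.

Every pair $(D,H)$ arises in this way: take as arrows the geometric points of a maximal \'etale subalgebra of the endomorphism algebra of the bimodule $H$. Over $\Om$ we get ordinary quiver representations. The Galois action on them permutes the arrows and multiplies them by scalars.

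If $\End X=\Om$, the algebra of linear endomorphisms of the underlying space of $X$ descends to a central simple algebra over $k([X])$. Call its class $\be(X)$. Equivalently, $-\be(X)$ is the class of the endomorphism algebra of any $k([X])$-form of a multiple of $X$. So $\be$ makes sense in other categories too. It is preserved by $k$-linear equivalences and negated by dualities.

An invariant integer function $w$ on arrows grades $T_D(H)$. Call $X$ \emph{$w$-integral} if it has a finite increasing filtration in which each arrow $e$ maps $F_n$ to $F_{n+w(e)}$. Equivalently, in some basis the directed graph of nonzero matrix entries has no cycle of negative weight. This also makes sense for rational $w$, and it gives the following.
\begin{itemize}
\item Integral representations form a Serre subcategory. It is everything if $w\ge0$ or $w$ is a coboundary. It consists of the nilpotent representations if $w<0$.
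\item In bounded dimension and for $N\gg0$, $X$ is $(Nw+w')$-integral if and only if it has a $w$-filtration with $\gr X$ $w'$-integral.
\item In bounded dimension, the set of $w$ for which $X$ is integral is a union of closed rational cones from a finite list.
\end{itemize}
Graded representations are representations of the \emph{cover} of $\Si$, which has vertices $(v,n)$ and arrows $(v,n)\to(v',n+w(e))$.

Let $\m$ be an invariant dimension vector, and $\th$ an invariant real linear function with $\th(\m)=0$. We use King's stability \cite{King}, with $\th\le0$ on subobjects of semistable objects. Write $\St(\Si,w,\th,\m)$ for the set of $w$-integral $\th$-stable representations of dimension $\m$. We always discard vertices outside the support of $\m$.

\subsection{Graded Higgs objects}\label{higgs}

For a $k$-quiver, a \emph{graded Higgs object}, or graded preprojective module, is a finite sum $X=\bigoplus_nX_n$ of representations, with maps $e^*:X_{v',n}\to X_{v,n+1}$ for $e:v\to v'$ satisfying $\sum_e[e,e^*]=0$. These are defined over $k$ using the dual bimodule of $H$. For a curve, a graded Higgs object is a finite sum of coherent sheaves with maps $X_n\to X_{n+1}\otimes\omega_C$. The locally free ones are the systems of Hodge bundles.

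Put $X(1)_n=X_{n+1}$. There are natural maps
\begin{equation}\label{serre}
\Ext^1(Z,Y)\cong\Ext^1(Y(1),Z)^*,\qquad\Ext^2(Z,Y)\hookrightarrow\Hom(Y(1),Z)^*.
\end{equation}
For curves this is Serre duality. For quivers it comes from the trace pairing on the standard complex, see \cite[Lem.~1]{CB}, whose graded part is
\[
\bigoplus_{v,n}\Hom(Z_{v,n},Y_{v,n})\to\bigoplus_a\Hom(Z_{s(a)},Y_{t(a)})\to\bigoplus_{v,n}\Hom(Z_{v,n},Y_{v,n+1}).
\]
Here $a$ runs over the graded arrows $e,e^*$. Write $\chi$ for its Euler characteristic.

For graded preprojective modules of graded dimension $\dd$ we shall use stability conditions
\begin{equation}\label{smooth}
\vartheta(v,n)=\th_v-\epsilon n,\qquad\epsilon>0,\qquad\vartheta(\dd)=0.
\end{equation}
If $Y,Z$ are semistable of slope zero, then $Y(1)$ is semistable of positive slope. So the complex has no $H^2$. Hence $\Ext^2(Z,Y)=0$, the difference $\dim\Hom-\dim\Ext^1$ equals $\chi$, and the semistable locus in the variety of modules is smooth.

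\subsection{Local quivers}

We consider three kinds of semistable objects, each for a stability condition $\th_0$ and a fixed slope.
\begin{itemize}
\item[(A)] $w$-integral semistable representations of a $k$-quiver.
\item[(B)] Semistable parabolic bundles $(E,\Ga_e\subseteq E|_e)$ on $\mathbb P^1$. Here $e$ runs over a finite invariant subset of $\A^1$, and the parabolic degree is $\deg E+\sum t_e\dim\Ga_e$, with invariant $t_e\in(0,1)$.
\item[(C)] Semistable graded preprojective modules, for a condition \eqref{smooth}.
\end{itemize}
In (B) there is no $\Ext^2$, and the Euler form on triples (rank, degree, $\dim\Ga_e$) is $bb'+bd'-b'd-\sum_e\ga_e(b'-\ga'_e)$.

Each such $X$ has a \emph{residue} $z$, which is a finite set of stable objects $s$ with multiplicities $m_s$. In (B) and (C) we take the stable factors of $X$. In (A) we choose a $w$-filtration with $\gr X$ semistable, and take the graded stable factors of $\gr X$, each shifted to have lowest degree zero. For $w=0$ these are again the stable factors of $X$.

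To justify the definition in (A), regard filtrations as graded lattices in $X[u^{\pm1}]$, by the Rees construction. Langton's algorithm \cite{Lan} produces a lattice with semistable reduction. It modifies along maximal destabilizing subobjects, so it preserves the grading. Given two such lattices, shift one so that $L\subseteq L'$. Then $T=L'/L$ is the cokernel of $L/u^nL\to L'/u^nL'$ for large $n$, so is semistable of slope zero. The kernel and cokernel of $u$ on $T$ have the same stable factors up to shift. By the snake lemma, so do $L/uL$ and $L'/uL'$.

The \emph{local quiver} $\Si_z$ is the $k(z)$-quiver with vertices $s\in z$, classes $\be(s)$, and $\dim\Ext^1(s,s')$ arrows of degree zero from $s$ to $s'$. In (A) it also has arrows of each degree $i\ne0$, counted by $\Ext^1$ with the corresponding shift of $s'$. All these numbers are determined by the Euler form. Put $w_z=N\deg-1$ for $N\gg0$.

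\begin{prop}\label{local}
The objects whose residues involve only members of $z$ form a Serre subcategory of the semistable objects. It is $k(z)$-linearly equivalent to the category of $w_z$-integral representations of $\Si_z$, where $N$ is taken large compared with the dimension. Hence, for $\th$ sufficiently near $\th_0$, the $\th$-stable objects with residue $z$ are identified with
\begin{equation}\label{fibre}
\St(\Si_z,w_z,\th_z,(m_s)).
\end{equation}
Here $\th_z$ is induced by $\th$. The identification is constructible over $k(z)$ and preserves $\be$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the category of iterated extensions of members of $z$, and in (A) of their shifts. It is a length category over the perfect field $k(z)$, with $\Ext^2=0$. Such a category is equivalent to the nilpotent modules over the tensor algebra given by its simple objects and their $\Ext^1$ bimodule \cite{Gab,JLMS}. This proves the first claim in (B) and (C).

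The equivalence is made by choosing a Wedderburn splitting and generators of the radical for the projective covers of the simples. In (A), make these choices once for each orbit of the shift. The equivalence then commutes with shifts.

A Rees module $L$ with $L/uL\in\mathcal C$ is the same as a compatible system of objects $L/u^nL$ of $\mathcal C$, with a degree one endomorphism $u$, flat modulo $u^n$. Flatness is an exactness condition. So the equivalence identifies filtered representations having $\gr X\in\mathcal C$ with filtered representations of $\Si_z$ having nilpotent associated graded. Every morphism becomes filtered after a shift, so inverting $u$ gives the required equivalence. Induced filtrations show that the subcategory is closed under subobjects and quotients of slope zero. For an extension, split it linearly and shift the filtration on the quotient far upwards.

For $\th$ near $\th_0$, every $\th$-stable object is $\th_0$-semistable, and its stability is tested on subobjects of the same $\th_0$-slope. This gives \eqref{fibre}. In bounded dimension the equivalences involve only finitely many truncations, so they are given by algebraic formulae.
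\end{proof}

In (A) we have
\begin{equation}\label{size}
\textstyle\sum_sm_s^2\le\sum_vm_v^2.
\end{equation}
Equality holds only if $z$ has exactly one member for each vertex $v$, one-dimensional and of multiplicity $m_v$.

\section{Inverting Brauer classes}\label{s3}

\subsection{Symmetric moduli problems}

A \emph{problem} is the set $\St$ of stable objects of a fixed class in (A), (B) or (C). In (C), a class means a graded dimension vector together with an irreducible component of the variety of modules. The Galois actions on components for $\Si$ and $\Si^-$ agree, since rescaling arrows preserves components. By smoothness, the component containing a semistable module is unique, and is determined by those of its stable factors. Thus a problem with no integrality condition is empty or geometrically irreducible.

A class has a Galois set of \emph{dimensions} $d_j$, with Brauer classes $\be_j$. In (A) and (C) these are the dimensions and classes at the vertices. In (B) they are $b,d,\ga_e$, with $\be_j=0$.

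A \emph{gerbed set} is a constructible set with a constructible family of central simple algebras, of classes $\be(x)$. It is \emph{admissible} for the given class if $\ind(\be(x)-\be_j)$ divides $d_j$ over $k(x,j)$, for all $x,j$. The set $\St$ is admissible, since each $d_j$ is the dimension of a twisted vector space, or a difference of two such. Throughout \S\ref{s3}, bijections must preserve $\be$, and the set $Z$ in the definition of $\approx$ must be admissible.

Recall that $\ind(\be+\be')$ divides $\ind\be\cdot\ind\be'$, and $\ind\be$ divides $[k':k]\ind\be_{k'}$. Our Euler forms are signed sums, over Galois orbits, of products of dimensions. We deduce two facts.
\begin{itemize}
\item The divisibility conditions needed to form $\Si_z$ hold whenever the members of $z$ are points of admissible sets.
\item A set admissible for $(\Si_z,(m_s))$ is admissible for the total class of $z$.
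\end{itemize}

\begin{dfn}
Let $\overline{\St}$ be the same problem for $\Si^-$, with the classes $\be(X)$ then negated. In (B) we only negate the $\be(X)$. The problem is \emph{symmetric} if $\St\approx\overline{\St}$.
\end{dfn}

The \emph{type} of a residue is the list of classes and multiplicities of its members.

\begin{prop}\label{transfer}
Fix a type. Suppose the problems $\cS_\ga$ from which its members are drawn are symmetric. Suppose also that its local problems \eqref{fibre}, for both $\St$ and $\overline{\St}$, are symmetric. Then the parts of $\St$ and $\overline{\St}$ of this type are related by $\approx$.
\end{prop}

\begin{proof}
Work over the field of definition of the type, which we may assume occurs. For an equivariant collection $\cS$ of admissible sets, let $F(\cS)$ be the union of the sets \eqref{fibre} over all $z$ of this type drawn from $\cS$. When the numbers of arrows are nonnegative, spreading out makes $F(\cS)$ a gerbed set, unique by the fibre principle.

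The given part of $\St$ is $F(\cS)$. The part of $\overline{\St}$ fibres over residues drawn from $\overline\cS$, and its fibres are obtained by applying the bar to \eqref{fibre}. So it is $\approx F(\overline\cS)$.

It remains to show $F(\cS)\approx F(\overline\cS)$. We prove this more generally with finitely many fixed members adjoined to $z$, by induction on the number of varying members. Choose $\cS_\ga\amalg Z_\ga\cong\overline\cS_\ga\amalg Z_\ga$ equivariantly in $\ga$. Then $F(\cS\amalg Z)\cong F(\overline\cS\amalg Z)$. On each side, fibre the part having some members in $Z$ over those members. By induction these two parts are related by $\approx$. Their dimension is less than that of $F(\cS)$, since $\dim Z_\ga<\dim\cS_\ga$ and the geometric fibres \eqref{fibre} depend only on the type. Now use \eqref{sub}.
\end{proof}

\begin{cor}\label{vary}
Consider problems with no integrality condition. Let $\th$ be near $\th_0$, and suppose Proposition \ref{transfer} applies to every strictly semistable type at $\th_0$. Then $\St(\th)$ is symmetric if and only if $\St(\th_0)$ is.
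\end{cor}

\begin{proof}
These types make up the complement of $\St(\th_0)$ in $\St(\th)$. As $\St(\th_0)$ is empty or dense, we may use \eqref{sub}.
\end{proof}

\subsection{All quiver problems are symmetric}

\begin{thm}\label{sym}
Every problem $\St(\Si,w,\th,\m)$ is symmetric.
\end{thm}

\begin{proof}
The \emph{size} of the problem is the pair $(\sum m_v^2,\text{ number of arrows})$, ordered lexicographically. We use induction on size, over all fields at once. We may assume $\Si$ is connected.

Duality gives $\overline{\St}\cong\St(\Si^{\rm rev},w,-\th,\m)$. This proves the theorem when $\Si$ has one vertex, so assume it has more. Let $G$ be the graph of orbits of vertices and arrows of $\Si$.

We shall use the following remark. If $w$ is not a coboundary, then the members of any residue are drawn from smaller problems on the cover. For if such a problem has the same value of $\sum m_v^2$, each vertex occurs in a single degree, and then some arrow is lost.

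Steps 1--4 treat all problems in which $G$ has at least two edges.
\smallskip

\noindent\emph{Step 1: $\th\ne0$, and $G$ is not a tree.} If $w$ is a coboundary, replace it by the characteristic function of an orbit of arrows lying on a cycle of $G$. This does not change $\St$. Take residues at $\th_0=\th$. Since $\th\ne0$, inequality \eqref{size} is strict. So Proposition \ref{transfer} applies to every type.
\smallskip

\noindent\emph{Step 2: $\th\ne0$, and $G$ is a tree with at least three vertices.} Here $w$ is a coboundary, so we take $w=0$. The space of nonzero invariant $\th$ with $\th(\m)=0$ is connected. Corollary \ref{vary} applies at each point of it, as \eqref{size} is strict. If $\th$ is positive at a sink then $\St$ is empty, and so symmetric.
\smallskip

When $\th=0$ the stable objects are the simple ones, so we may assume $\Si$ is strongly connected.
\smallskip

\noindent\emph{Step 3: $\th=0$, and $G$ is a directed cycle with at least two vertices.} If the total weight of the cycle is negative, $\St$ is empty. Otherwise we may take $w=0$. Apply Corollary \ref{vary} at $\th_0=0$, with a small $\th'\ne0$. The problem for $\th'$ is covered by Step 1. Each local problem is smaller, or else is a base change of $\St(\Si,-1,\th',\m)$, which is also covered by Step 1.
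\smallskip

\noindent\emph{Step 4: $\th=0$, and $b_1(G)\ge2$.} As in Step 1, assume $w$ is not a coboundary. Choose a positive invariant function $h$ on arrows whose class in $H^1(G,\mathbb Q)$ is independent of that of $w$. Then no $w_t=w-th$ is a coboundary.

The set $\St(w_t)$ is empty for $t\gg0$. As $t$ decreases it changes at finitely many rational values, and it has already changed at each of these. At such a value take residues for a positive integer multiple of $w_t$. Each local problem is smaller, or else is a base change of $\St(w_{t+\eta})$ for small $\eta>0$. So Proposition \ref{transfer} and descending induction show that every $\St(w_t)$ is symmetric.
\smallskip

If $G$ has only one edge, there is no room to vary $w$ or $\th$. We shall make room by subdividing the arrows. This needs two preparations.
\smallskip

\noindent\emph{Step 5: parabolic problems of rank $b$ with $b^2\le\sum m_v^2$ are symmetric.} Use induction on $b$. Each local problem has $\sum m_s^2<b^2$, or has one vertex. So by Corollary \ref{vary}, symmetry does not depend on the weights $t_e$.

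Put $|\ga|=\sum\ga_e$. Parabolic duality sends $E$ to $\ker(E^*\to\bigoplus_e\Ga_e^*)$, with its induced subspaces of dimension $\ga_e$. It gives
\[\overline{\St}(b,d,\ga,t)\cong\St(b,-d-|\ga|,\ga,1-t).\]
For small weights the bundle $E$ must be semistable. So if $b\nmid d$, the problem is empty for small weights. If $b\nmid d+|\ga|$, it is empty for weights near $1$, by duality. In the remaining case take all $t_e=\frac12$. Duality followed by tensoring with a line bundle then gives $\overline{\St}\cong\St$.
\smallskip

\noindent\emph{Step 6: linked problems.} Call a quiver problem with $w=0$ \emph{linked} if its vertices split into invariant sets $I_0,I_1,L$ with these properties: every arrow goes from $L$ to $I=I_0\cup I_1$; each vertex of $L$ has at most one arrow to $I_0$ and at most one to $I_1$; and $\th>0$ on $L$. Its \emph{reduced size} is
\[\textstyle\bigl(\sum_{v\in I}m_v^2,\text{ number of vertices of $L$ with two arrows}\bigr).\]
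We claim a linked problem is symmetric if its reduced size is less than the size of our original problem.

Every stable factor is nonzero on $I$, so \eqref{size} holds with the right hand sum taken over $I$. In the case of equality there is one factor $B_v$ for each $v\in I$. It is one-dimensional at $v$ and at some adjacent vertices of $L$, and zero elsewhere. We call it a \emph{block}. The local quiver then has one arrow $v\to v'$ for each vertex of $L$ which lies in $B_v$, maps to $v'$, and does not lie in $B_{v'}$. Thus all local problems have size at most the reduced size.

The stable factors of a strictly semistable object lie in linked problems of smaller reduced size. So by induction and Corollary \ref{vary} we may vary $\th$ freely, keeping it positive on $L$. If $I_0,I_1$ are both nonempty, make $\th$ positive on $I_0$. The problem is then empty.

Otherwise, by connectedness, $I$ is a single vertex $v$, and the objects are systems of subspaces $\Ga_e$ of a vector space $M$. The twisting just adds $\be_v$ to every Brauer class, in both $\St$ and $\overline{\St}$, so we may ignore it. Embed $L$ equivariantly in $\A^1$. Then $M\mapsto M\otimes\mathcal O$ identifies our problem with a parabolic problem of degree zero, whose weights are a small multiple of $\th|_L$. Step 5 proves the claim.
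\smallskip

Now let $G$ have one edge. Form $\hat\Si$ by replacing each arrow $e:v\to v'$ by a vertex $e$ with arrows $v\leftarrow e\to v'$. Give it the class $\be_v=\be_{v'}\in\Br k(e)$ and the dimension $m_v$. When $\th$ is positive on the new vertices, a stable object consists of spaces $M_v$ and subspaces $\Ga_e\subseteq M_v\oplus M_{v'}$.

Suppose all $m_v$ are equal. Put
\[\th^{\rm mid}=\textstyle\sum_{e:v\to v'}(2\dim\Ga_e-\dim M_v-\dim M_{v'}).\]
Replace $M_v$ by $M_v^*$ and $\Ga_e$ by its annihilator. The largest subobject on subspaces $M'_v$, and the largest subobject on their annihilators, have the same value of $\th^{\rm mid}$. So this duality preserves stability, and
\begin{equation}\label{mid}
\overline{\St}(\hat\Si,\th^{\rm mid})\cong\St(\hat\Si,\th^{\rm mid}).
\end{equation}
Also in this case, a residue made of blocks assigns each $e$ to exactly one of its two ends. Its local quiver is the corresponding reorientation of $\Si$. Call it \emph{mixed} if some arrows are reversed and some are not. A mixed local quiver has at least two orbits of arrows over $k(z)$, so it is covered by Steps 1--4.
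\smallskip

\noindent\emph{Step 7: $G$ is one edge with distinct ends.} Let $\m$ equal $a$ on sources and $b$ on sinks. We may assume $\th$ is positive on sources, as otherwise $\St$ is empty. Define
\[\hat\th=\th+N\textstyle\sum_{e:v\to v'}(\dim\Ga_e-\dim M_v),\qquad N\gg0.\]
Stability forces each $\Ga_e\to M_v$ to be invertible, and $\St(\hat\Si,\hat\th)=\St(\Si,\th)$. We now vary $\hat\th$, keeping it positive on the $\Ga_e$ and negative on the sinks of $\Si$. Step 6 applies to all proper stable factors. All local problems are smaller, except those made of blocks.

If $a\ne b$, a residue made of blocks must assign every $e$ to its source alone. It would then contain the simple object at a sink of $\Si$, which has negative slope. So there is no such residue. Move until $\hat\th$ is positive on the sources of $\Si$, where the problem is empty.

If $a=b$, move along the segment to $\th^{\rm mid}$. On this segment $\hat\th$ is negative on every $M_v$, so every residue made of blocks is mixed. Now use Corollary \ref{vary} and \eqref{mid}.
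\smallskip

\noindent\emph{Step 8: $G$ is one loop.} Then all $m_v$ are equal and $\th=0$. We may assume $\St\ne\emptyset$, so $w\ge0$ and $\St$ is the set of all simple representations. Give the arrows $e\to v$ and $e\to v'$ of $\hat\Si$ weights $0$ and $1$, and take residues on $\St(\hat\Si,\th^{\rm mid})$.

The members of these residues lie in linked problems on the cover, with $I_0,I_1$ given by parity of degree. These have smaller reduced size, because $\Si$ has a directed cycle. All local problems are smaller or mixed, with two exceptions. One is $\Si$ with positive weights, whose fibre is $\St$. The other is $\Si^{\rm rev}$ with negative weights, whose fibre is empty. Both residues have slope zero blocks, since every vertex of $\Si$ has equal in- and out-valence.

Finally $\St$ is dense in the irreducible set $\St(\hat\Si,\th^{\rm mid})$, as the two have equal dimension. So Proposition \ref{transfer}, \eqref{mid} and \eqref{sub} complete the proof.
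\end{proof}

\begin{cor}\label{symC}
If $\Si$ is acyclic, every problem of kind {\rm(C)} is symmetric.
\end{cor}

\begin{proof}
Use induction on total dimension. By Theorem \ref{sym} and Corollary \ref{vary} we may vary $\th$ in \eqref{smooth}. If no arrow joins two vertices of the ungraded support, the only stable objects are simple, and the claim is clear.

Otherwise let $n$ be the top degree of $\dd$, and $I$ the set of sinks of its support in degree $n$. Then $I$ is invariant, and is a proper subset of the ungraded support. Every module has a simple subobject at $(v,n)$ for $v\in I$. So no module is semistable when $\th$ is a large multiple of the characteristic function of $I$, plus the constant which normalizes it.
\end{proof}

\section{Wall-crossing for indecomposables}\label{s4}

In this section $\approx$ again refers to constructible sets without Brauer classes.

\subsection{Duality for matrix problems}

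\begin{dfn}
A \emph{matrix problem} consists of the following finite-dimensional data over $\Om$:
\begin{itemize}
\item an algebra $R$ with radical $J$, and $R$-modules $V_i$ whose sum $V$ is faithful and whose dimensions have greatest common divisor $1$;
\item $R$-bimodules $W_1\subseteq W_2\subseteq W$;
\item elements $x_0\in W/W_2$ and $y_0\in W_1^*$ commuting with $R$.
\end{itemize}
A \emph{$k$-structure} on it is a group $\Ga$ of semilinear automorphisms of these data, which is an extension of $\Aut(\Om/k)$ by $R^\times$ acting naturally. We require $\Ga$ to contain the Galois action on some model of the data over a finite extension of $k$.

Let $x\in W/W_1$ lift $x_0$, and $y\in W_2^*$ extend $y_0$. Define $\mu(x,y)\in R^*$ by $a\mapsto\langle y,[a,\tilde x]\rangle$, for any lift $\tilde x\in W$ of $x$. Write $R_x,R_y$ for the centralizers. Let $\cX$ be the set of $R^\times$-orbits of those $x$ for which $R_x$ is local and $\mu(x,y)=0$ for some $y$. Define $\cY$ by exchanging the roles of $x$ and $y$. Both are constructible over $k$.
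\end{dfn}

By linear algebra, $\mu(x,y)=0$ is solvable for $y$ exactly when $\mu(x,y)$ vanishes on $R_x$, and this restriction does not depend on $y$. In the \emph{linear} case $W_1=0$, $W_2=W$, the sets $\cX,\cY$ are just the indecomposable orbits in $W$ and $W^*$. The \emph{size} of a matrix problem is $(\dim R/J,\dim W_2/W_1)$, ordered lexicographically.

\begin{thm}\label{dual}
Every matrix problem with a $k$-structure satisfies $\cX\approx\cY$.
\end{thm}

The proof in \S\ref{pf} is an induction which uses the next proposition.

\subsection{From indecomposables to stable objects}

We work in one of two settings.

In the first, $\al$ is an invariant dimension vector for a $k$-quiver, and $\rk$ is total dimension. We assume $D$ has orthogonal idempotents $e_i$ with sum $1$, such that the numbers $\dim e_iX$ have greatest common divisor $1$ for $X$ of class $\al$. We take an invariant integral $\th$ with $\th(\al)=0$, and $\th(\al')\ne0$ for $0<\al'<\al$.

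In the second, $\al$ specifies the rank $r$ and determinant $L$ of a bundle on $C$, and $\th=r\deg-\deg L\cdot\rk$.

Let $N(\al)$ be the set of $\th$-stable graded Higgs objects of total class $\al$, up to shift.

\begin{prop}\label{window}
Suppose Theorem \ref{dual} holds for the linear problems \eqref{flip} below. Then $\Ind(\al)\approx N(\al)$.
\end{prop}

\begin{proof}
For $t>0$ define a slope on graded Higgs objects by
\[\mu_t(X)=\bigl(t\,\th(X)+\textstyle\sum_nn\rk X_n\bigr)/\rk X,\]
with torsion objects having slope $+\infty$. Then $\mu_t(X(1))=\mu_t(X)-1$. Let $I(t,c)$ be the set of indecomposable graded Higgs objects of total class $\al$ whose Harder--Narasimhan slopes lie in $(c,c+1]$.
\smallskip

\noindent\emph{Boundedness.} These sets are bounded uniformly in $t$, for bounded $c$. The degrees occurring in $X$ form an interval, and their weighted mean lies in $(c,c+1]$. This is enough for quivers.

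For curves, suppose the underlying bundle has a gap greater than $2g-2$ between consecutive ordinary Harder--Narasimhan slopes. The part $Y$ above the gap is a graded Higgs subobject. Put $Z=X/Y$. The extension splits as a graded bundle, so indecomposability forces $Z_n\ne0\ne Y_{n+1}$ for some $n$. But then the subobject $Y_{\ge n+1}$ and the quotient $Z_{\le n}$ have $\mu_t$-slopes differing by more than $1$. This is a contradiction. The same splitting argument shows that $\Ind(\al)$ is bounded.
\smallskip

\noindent\emph{The two ends.} The top graded piece of $X$ is a subobject, and the bottom piece is a quotient. So by boundedness, for small $t$ the set $I(t,-\frac12)$ is $\Ind(\al)$, placed in degree zero. For large $t$ its objects are $\th$-semistable, and hence stable. Conversely a stable object is $\mu_t$-stable for large $t$, and exactly one of its shifts has mean degree in $(-\frac12,\frac12]$. So then $I(t,-\frac12)=N(\al)$.
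\smallskip

\noindent\emph{Crossing a wall.} The set $I(t,c)$ is locally constant away from a locally finite collection of lines, each the graph of a function of $t$. Also $I(t,c)=I(t,c+\eta)$ for small $\eta>0$. So it suffices to prove $I(t,c)\approx I(t,c-\eta)$. Objects $X,X'$ of these two sets have canonical exact sequences
\[0\to Y\to X\to Z\to0,\qquad0\to Z\to X'\to Y(1)\to0.\]
Here $Y$ is zero or semistable of slope $c+1$, and $Z$ has slopes in $(c,c+1)$. Fibre both sets over the pairs $b=([Y],[Z])$, and put
\begin{equation}\label{flip}
R=\End Y\times\End Z,\qquad W=\Ext^1(Z,Y).
\end{equation}
The map $\End X\to R$ has square-zero kernel, and its image is the centralizer of the extension class. So the first fibre is $\cX$. By \eqref{serre} the second is $\cY$.

For the $V_i$ take the spaces $e_i(Y\oplus Z)$. On a curve take the sections of two consecutive large twists of $Y\oplus Z$ by a $\K$-point. Their dimensions are coprime because $r$ and $\deg L$ are. The semilinear automorphisms of $(Y,Z)$ give a $k(b)$-structure. Now apply the fibre principle.
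\end{proof}

\subsection{Proof of Theorem \ref{dual}}\label{pf}

Use induction on size, over all fields. Put $U=W_2/W_1$. If $U=0$ there is nothing to prove.

Suppose there is a $\Ga$-stable bimodule $W'$ strictly between $W_1$ and $W_2$. Consider pairs $x'\in W/W'$, $y'\in W'^*$ lying over $x_0,y_0$. Let $\mathcal Z$ be the set of $R^\times$-orbits of such pairs for which $R_{x'}\cap R_{y'}$ is local, and $a\mapsto\langle y',[a,\tilde x']\rangle$ vanishes on it. Over the orbit of $x'$, the fibres of $\cX$ and $\mathcal Z$ are the two sets attached to
\[(R_{x'},\ W_1\subseteq W'\subseteq W,\ x',\ y_0).\]
The stabilizer of $x'$ in $\Ga$ gives this a structure over the field generated by that orbit. It is a smaller problem, so $\cX\approx\mathcal Z$. Fibring over $y'$ gives $\mathcal Z\approx\cY$ in the same way.

So assume there is no such $W'$. Then $JU=UJ=0$. The maps $J\to U$ and $J\to U^*$ given by $a\mapsto[a,x]$ and $a\mapsto[a,y]$ are bimodule maps independent of $x,y$. Each is therefore zero or surjective. Choose a Wedderburn complement $S$ to $J$.

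Suppose the first map is surjective. Then $1+J$ acts transitively on the $x$, and the equation $\mu(x,y)=0$ has at most one solution $y$ for each $x$. So $\mu^{-1}(0)$ is empty or a single $R^\times$-orbit. In the second case choose $x$ commuting with $S$. By uniqueness $y$ commutes with $S$ too. Thus $\cX,\cY$ are both a point if $\mu^{-1}(0)\ne\emptyset$ and $S=\Om$, and are both empty otherwise. The same argument applies if the second map is surjective.

Suppose both maps vanish. Then $1+J$ acts trivially on the $x$ and $y$, and $\mu|_J$ is constant. If it is nonzero, both sets are empty. If it is zero, the solvability conditions always hold, as we see by splitting $W_1\subseteq W_2\subseteq W$ as $S$-bimodules. The $x$ commuting with $R$ form an affine space over $k$. Choose a $k$-point of it as origin, and do the same for $y$. Then $\cX,\cY$ are the indecomposable $(R/J)^\times$-orbits in $U,U^*$.

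Let $V'=\bigoplus_nJ^nV/J^{n+1}V$. The algebra $\End_{R/J}(V')$ and the space of bimodule maps $U\to\End_\Om(V')$ are fixed by $R^\times$. So they descend to a pair $(D,H)$ over $k$, and thus give a $k$-quiver $\Si$. Each $x\in U$ makes $V'$ a representation of $\Si$, with a fixed dimension vector $\m$. Hence
\[\cX=\Ind(\Si,\m),\qquad\cY=\Ind(\Si^{\rm rev},\m)\cong\Ind(\Si^-,\m),\]
the last by duality. The $V_i$ give the idempotents required in Proposition \ref{window}. They also show that the sums of $\m$ over the orbits of vertices have greatest common divisor $1$.

We may assume $\Si$ is connected. If it has one orbit of vertices, it has a single vertex, of dimension $1$. Then $\cX,\cY$ are vector spaces over $k$ of equal dimension. Otherwise, as $H$ is simple, $\Si$ has one orbit of sources and one of sinks. Choose an invariant $\th$ with $\th(\m)=0$ which is positive on sources. It is generic, by coprimality.

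We claim that all the problems \eqref{flip} for $\Si$ and $\Si^-$ are smaller than the present one. Their algebras embed in $\prod_v\mathrm{Mat}_{m_v}(\Om)\cong S$. So their semisimple parts are smaller, unless $Y\oplus Z$ is a sum of simple objects. In that case $\Ext^1(Z,Y)=0$. For $\mu_t$ decreases along an arrow $e$, and increases by more than $1$ along an arrow $e^*$, whereas from $Z$ to $Y$ it increases by an amount in $(0,1)$.

So Proposition \ref{window} applies by induction. As $\th$ is generic, $\th$-stability agrees with \eqref{smooth} for small $\epsilon$, after adding a normalizing constant. Corollary \ref{symC} then gives
\[\Ind(\Si,\m)\approx N(\Si,\m)\approx N(\Si^-,\m)\approx\Ind(\Si^-,\m).\]
This proves Theorem \ref{dual}, and so Proposition \ref{window} holds unconditionally.\qed

\section{Cell decompositions}\label{s5}

\subsection{Cellular families}

In this section all quivers are ordinary quivers over $\K$. A \emph{class} is a dimension vector, lying in a lattice $\Lambda$ with Euler form $\chi$. Write $|\m|=\sum m_v$, and $\mathrm{div}(\ga)$ for the divisibility of $\ga$. Divisible classes occur at walls, so we need an analogue of a cell for them.

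A \emph{family} is a constructible set of polystable objects. An \emph{isomorphism} of families is a pseudoisomorphism $y\mapsto y'$ such that the stable factors of $y$ and $y'$ form isomorphic Galois sets over $k(y)$, with the same multiplicities, classes and Brauer classes. In a product of families we take the disjoint union of the sets of factors.

Write $P(Q,w,\th,\m)$ for the family of $w$-integral polystable representations of dimension $\m$ all of whose stable factors have class on the ray through $\m$. Define $P(\vartheta,\dd)$ in case (C) in the same way.

\begin{dfn}
A \emph{basic family} of class $\ga\in\Lambda$ is the family of all $w'$-integral semisimple representations of dimension $\m'$ of a quiver $Q'$. Here each vertex of $Q'$ is given a nonzero class on the ray through $\ga$, so that $\m'$ has class $\ga$ and $\chi$ pulls back to the Euler form of $Q'$. A family $Y$ is \emph{cellular} if $Y\amalg B\cong B'$, where $B,B'$ are finite disjoint unions of basic families.
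\end{dfn}

If two of $Y$, $Y'$, $Y\amalg Y'$ are cellular, so is the third. A basic family has $|\m'|\le\mathrm{div}(\ga)$. So for indivisible $\ga$ it is an affine space of dimension at most $1-\chi(\ga,\ga)$.

Group the members of a residue according to the rays through their classes. This divides the set of residues into finitely many products $Y_1\times\dots\times Y_l$, where the $Y_j$ are families of the form $P$, with classes $\ga_j$ on distinct rays.

\begin{lem}\label{celltr}
Let $\th$ be near $\th_0$, and let $T$ be the part of $P(\th)$ lying over $\prod Y_j$. Suppose each $Y_j$ is cellular. Suppose also that $P(Q',w',\th',\m')$ is cellular whenever
\begin{itemize}
\item the vertices of $Q'$ have classes on the rays through the $\ga_j$, and $\th'$ is induced by $\th$;
\item $\m'$ has class on the ray defining $P(\th)$, and $|\m'|\le\sum_j\mathrm{div}(\ga_j)$.
\end{itemize}
Then $T$ is cellular.
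\end{lem}

\begin{proof}
Assume all $Y_j$ are nonempty. Multiplying out gives $\prod Y_j\amalg B\cong B'$, where $B,B'$ are unions of products $\prod B_j$ of basic families, say for data $(Q_j,w_j,\m_j)$.

For such a product form $Q'$ from $\coprod Q_j$ by adding arrows. Add arrows of degree zero between different $Q_j$, and in case (A) arrows of each degree $i\ne0$, in the numbers prescribed by the (shifted) Euler form. These numbers are nonnegative. For each is a positive multiple of $-\chi(s,s')$, for nonisomorphic stable objects $s,s'$ of the same slope.

Keep the weights $w_j$, and give a new arrow of degree $i$ the weight $N^2i-N$, for $N\gg0$. Call the result $w'$. A representation of dimension $\sum\m_j$ is $w'$-integral exactly when it is integral for the degree, and its residue at stability zero lies in $\prod B_j$. The local quivers at these residues are given by the same Euler forms as in the original category.

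By Proposition \ref{local} and the fibre principle, $T\amalg T'\cong T''$, where $T',T''$ are the corresponding families of $\th'$-polystable representations over $B,B'$. Grouping factors by rays in $\Z^{Q'_0}$ writes $T',T''$ as unions of products of families $P(Q',w',\th',\m')$. These families are cellular by hypothesis, and their rays all map to the one ray in $\Lambda$. Finally, a product of their basic families is basic for $\Lambda$. To see this, join the quivers by the prescribed numbers of arrows, which are nonnegative as before, and give these arrows very negative weights.
\end{proof}

\begin{prop}\label{cells}
Every $P(Q,w,\th,\m)$ is cellular. If $Q$ is acyclic, every $P(\vartheta,\dd)$ is cellular.
\end{prop}

\begin{proof}
For the first claim use induction on $|\m|$. For fixed $|\m|$ we treat $\th\ne0$ first, by induction on the size used in Theorem \ref{sym}. We may assume $Q$ is connected. If it has one vertex, the family is basic.

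At any $\th_0\ne0$ we have $\sum\mathrm{div}(\ga_j)<|\m|$, since the stable factors cannot all be one-dimensional. So Lemma \ref{celltr} applies there whenever the $Y_j$ are cellular.

Let $\th\ne0$. If $Q$ is not a tree, arrange that $w$ is not a coboundary, as in Step 1 of Theorem \ref{sym}. Take residues at $\th_0=\th$. The $Y_j$ come earlier in the induction, so $P$ is cellular.

If $Q$ is a tree, take $w=0$. For $\th$ near $\th_0\ne0$, the part of $P(\th)$ with $l=1$ is $P(\th_0)$, and the rest is cellular. If $Q$ has at least three vertices we can thus move to a $\th$ for which $P$ is empty. If it has two, $P$ is empty or is a single multiple of a rigid stable object, which is basic.

Now let $\th=0$. Choose a small $\th'\ne0$, and map $P(Q,w,\th',\m)$ to ordinary semisimplifications, which are $w$-integral. The part with $l=1$ is $P(Q,w,0,\m)$. For the other parts, each family required by Lemma \ref{celltr} has smaller total dimension, or has the same total dimension and nonzero stability. So these parts are cellular, and the first claim follows.

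For the second, use induction on $|\dd|$. By the first claim and Lemma \ref{celltr}, cellularity is unchanged as $\th$ varies in \eqref{smooth}. As in Corollary \ref{symC}, we can move to an empty family, unless the support has no arrows. In that case $P$ is empty or is a single multiple of a simple object.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
Assume $\Ind(Q,\al)$ is nonempty, of dimension $n$. Reverse some arrows to get an acyclic quiver $Q'$. Fibre over the representations of the unchanged arrows and apply Theorem \ref{dual}, taking the vertex spaces as the $V_i$. With Proposition \ref{window} this gives
\[\Ind(Q,\al)\approx\Ind(Q',\al)\approx N(Q',\al).\]

The set $N=N(Q',\al)$ is a finite union, over graded dimensions $\dd$ up to shift, of moduli spaces of stable modules. The graded double of $Q'$ is acyclic, so these are projective \cite{King}. By \S\ref{higgs} they are smooth of dimension $1-\chi(\dd,\dd)$, and this is at most $n$ when they are nonempty. Each $\dd$ is indivisible. So Proposition \ref{cells} gives
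\[N\amalg B\cong B',\]
where $B,B'$ are finite disjoint unions of affine spaces of dimension at most $n$. In particular $N$ contains a copy of a dense open subset of $\A^n$. Lemma \ref{cancel} now gives $N\cong\Ind(Q,\al)$.

Spread out the bijection $\Ind(Q,\al)\amalg B\cong B'$ and specialize it to a finite field. By Lang's theorem, the Frobenius-fixed isomorphism classes are those of absolutely indecomposable representations. Counting over all finite extensions shows that $B'$ has $c_i$ more copies of $\A^i$ than $B$. We have $c_i\ge0$ by \cite{CBV}. Therefore
\[\Ind(Q,\al)\amalg B\cong\coprod\nolimits_i(\A^i)^{\amalg c_i}\amalg B,\]
and Lemma \ref{cancel} removes the affine spaces in $B$ one at a time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Proposition \ref{window} gives $\Ind(r,L)\approx N(r,L)$. The latter is the fixed locus of the scaling action on the smooth moduli space of stable trace-free Higgs bundles with determinant $L$ \cite{Sim1}. It is closed in the nilpotent cone, which is projective of dimension $n=(r^2-1)(g-1)$. So $N(r,L)$ is smooth and projective, of dimension at most $n$. One of its components is the moduli space of stable bundles with determinant $L$. This has dimension $n$, and is rational by King and Schofield \cite{KS}. Lemma \ref{cancel} gives $\Ind(r,L)\cong N(r,L)$.
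\end{proof}

\end{document}
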